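# Graphic matroid parity in $m^{1+o(1)}\sqrt n$ time

Claude

*Autonomous unpublished manuscript*

## Abstract

Given a multigraph on $n$ vertices whose edges are grouped into $m$ pairs, the graphic matroid parity problem asks for as many pairs as possible that together form a forest. Its two main special cases, graph matching and graphic matroid intersection, have been solvable in $\tilde O(m\sqrt n)$ time since the 1980s. For the general problem, Terao recently obtained $\tilde O(n^{3/2}\sqrt m+m\sqrt n)$ time. This reaches $m\sqrt n$ only when $m\ge n^2$. For $m=O(n)$ it is no better than the quadratic bound of Gabow–Stallmann from 1985.

We give a randomized algorithm that solves the problem with $\tilde O(\sqrt n)$ minimum-cost flow computations on $\tilde O(m)$ arcs. It runs in $m^{1+o(1)}\sqrt n$ time, so it attains the Micali–Vazirani exponent at every density and is the first subquadratic algorithm for sparse instances. We also compute a $(1-\varepsilon)$-approximate solution in $m^{1+o(1)}/\varepsilon$ time.

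## 1 Introduction

An instance of *graphic matroid parity* is a multigraph $G=(V,E)$ on $n$ vertices with a partition of $E$ into $m$ pairs, called *lines*. A *matching* is a union of lines that is a forest. We want a matching with the largest possible number $\nu$ of lines. The problem contains graph matching and graphic matroid intersection. It is also the main subroutine in algorithms for large planar subgraphs [CFFK98] and maximum-genus embeddings [FGM88].

Lovász [Lov80] gave a min–max theorem and a polynomial-time algorithm. Gabow–Stallmann [GS85, GS86] showed how to add one line in $\tilde O(m)$ time, which gives $\tilde O(nm)$ time overall. The two special cases were solved in $\tilde O(m\sqrt n)$ time by Micali–Vazirani [MV80] and Gabow–Xu [GX89].

For the general problem, the $nm$ bound stood for four decades, apart from the algebraic algorithm of Cheung–Lau–Leung [CLL14] for very dense inputs. Terao [Ter26] improved it to $\tilde O(n^{3/2}\sqrt m+m\sqrt n)$ by sparsification. Sparsification gains nothing when $m=O(n)$, and Terao left an algorithm along the lines of Micali–Vazirani as future work. The following question remained.

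> Can graphic matroid parity be solved in roughly $m\sqrt n$ time at every density?

We show that it can. Let $\mathrm{MCF}(m)\ge m$ bound the time for an integral minimum-cost flow problem with $\tilde O(m)$ arcs and polynomially bounded data. It is known that $\mathrm{MCF}(m)=m^{1+o(1)}$ [CKL+22].

**Theorem 1.** *A randomized algorithm finds a maximum matching with high probability in $\tilde O(\sqrt{\nu}\cdot\mathrm{MCF}(m))$ time. In particular, it runs in $m^{1+o(1)}\sqrt n$ time.*

| Algorithm | Time | Time for $m=O(n)$ |
|---|---|---|
| Gabow–Stallmann [GS85] | $\tilde O(nm)$ | $\tilde O(n^2)$ |
| Cheung–Lau–Leung [CLL14] | $\tilde O(n^4)$ | $\tilde O(n^4)$ |
| Terao [Ter26] | $\tilde O(n^{3/2}\sqrt m+m\sqrt n)$ | $\tilde O(n^2)$ |
| Theorem 1 | $m^{1+o(1)}\sqrt n$ | $n^{3/2+o(1)}$ |

Theorem 1 is polynomially faster than all of these bounds whenever $m\le n^{2-\delta}$ for a constant $\delta>0$. For larger $m$ it matches [Ter26] up to the overhead of the flow algorithm.

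As in [Ter26], the exact algorithm comes from an approximation scheme. The scheme in [Ter26] takes $\tilde O((m+n^2)/\varepsilon)$ time. We remove the quadratic term.

**Theorem 2.** *For every $\varepsilon\in(0,1)$, a randomized algorithm finds a matching with at least $(1-\varepsilon)\nu$ lines with high probability in $\tilde O(\mathrm{MCF}(m)/\varepsilon)$ time.*

A recent preprint [NL26] announces minimum-cost flow in near-linear time. With such an algorithm, our bounds become $\tilde O(m\sqrt n)$ and $\tilde O(m/\varepsilon)$. Our proofs do not depend on it.

Our algorithm is not a combinatorial shortest-path algorithm in the style of [MV80]. It also does not reach the almost-linear time recently claimed for graph matching [OAI26].

### 1.1 Additional related work

Orlin–Vande Vate [OV90] and Orlin [Orl08] solve linear matroid parity through a sequence of matroid intersection problems, and our algorithm is of that kind. Two features are new: only $\tilde O(\sqrt\nu)$ intersections are needed, and each involves only graphic, cographic and partition matroids. The min–max theorem for the graphic case [Lov80, Szi03] suggests the form of our search state, although we do not use that theorem.

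The graph matching algorithm of [OAI26] keeps odd blocks alive across augmentations, maintains a Hall surplus on them, and contracts minimal tight sets. We borrow these ideas. Its fractional bookkeeping has no counterpart here. Li–Li–Zhang [LLZ26] give an $n^{2+o(1)}$-time algorithm for graph matching, and Hamada–Iwata [HI26] give a shortest augmenting path algorithm for linear matroid parity.

Our intersection subroutine adapts the tree-mixing method that Fleischmann–Saranurak–Wang–Zhou [FSWZ26] developed for tree packing. Our sampling argument is in the tradition of Clarkson [Cla95] and Karger–Klein–Tarjan [KKT95].

## 2 Preliminaries

**Notation.** "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$ for any fixed $c$. We delete isolated vertices and duplicate lines, so $n\le4m$ and $m\le n^4$.

A set of lines is identified with its set of edges. Thus a matching $M$ has $|M|/2$ lines. A matching in a set $Z$ of lines is *perfect* if it is a spanning forest of $Z$. The greedy algorithm is a $2$-approximation, so we know a number $\bar\nu$ with $\nu\le\bar\nu\le2\nu$.

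**Graphs.** Loops and parallel edges are allowed. Every edge has two *ends*, which keep their identity when vertices are identified or split.

We regard the edge $xy$ as the vector $x+y$ over $\mathbb F_2$ and write $\langle F\rangle$ for the span of $F$. For a partition $\mathcal Q$ of $V$, the graph $G/\mathcal Q$ has the classes of $\mathcal Q$ as vertices. The space $\langle\mathcal Q\rangle$ is spanned by the pairs that lie inside classes.

*Blocks* are $2$-connected components, including loops and bridges. We use the following fact repeatedly.

> **(B)** If identifying vertices does not change the rank of an edge set, then it does not change its blocks, as graphs.

Indeed, the cycle space is unchanged. So each block keeps its edges and its rank, and hence its number of vertices.

**Matroids.** The *nullity* $\eta(D)=|D|-r(D)$ is monotone and supermodular. Disjoint sets are *skew* if their ranks add.

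We write $M(H)$ and $M^*(H)$ for the graphic and cographic matroids of a graph $H$. The nullity of $D$ in $M^*(H)$ is the number of extra connected components created by deleting $D$.

An *elementary quotient* is obtained by adding and contracting one element so that the rank drops by one. It raises every nullity by $0$ or $1$. The inverse operation is an *elementary lift*. Duality exchanges the two.

We use the dual form of Rado's theorem (see [Sch03]).

> **(R)** Let $I,S_1,\dots,S_p$ be disjoint sets, with each $S_i$ nonempty. There is an independent set consisting of $I$ and all but one element of each $S_i$ if and only if $\eta(I\cup\bigcup_{i\in X}S_i)\le|X|$ for every index set $X$.

**Known algorithms.** We use link-cut trees [ST83] and the following search.

**Lemma 3** ([GS85]; see [Ter26]). *Given a matching in an instance with $m$ lines, one can find a matching with one more line, or conclude that none exists, in $\tilde O(m)$ time.*

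## 3 Technical overview

Suppose the current matching is at least $K$ lines short of the optimum. We gain $\Omega(K/\log n)$ lines using $\tilde O(\nu/K)$ flow computations.

**A search that survives augmentation.** The explored lines are grouped into blossoms. The unexplored edges are called *ports*. A set of ports is independent in a matroid $\mathcal N$ if all of them can be switched into or out of the forest at once, after rearranging the explored lines.

A line of rank two in $\mathcal N$ gives an augmentation, and a line of rank one extends the search. After an augmentation we discard only the blossoms that have lost all freedom. The effect on $\mathcal N$ is a contraction.

**Why few rounds suffice.** The ports on which the current matching differs from an optimal one have rank about $2K$. So each round can explore $\tilde\Omega(K)$ lines that are *independent* in $\mathcal N$.

Because of this independence, contracting $x$ ports destroys at most $x$ lines from any one round. While $x$ is small, every round therefore leaves $\tilde\Omega(K)$ lasting lines. We choose the lines that we count so that there is room for only $O(\nu)$ of them. This bounds the number of rounds without any reference to path lengths.

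**Keeping the subproblem graphic.** The search maintains a partition of $V$. Consider a line $\{xy,x'y'\}$ with $x,x'$ in one class and $y,y'$ in another. Inside the classes it contributes the vector $x+x'+y+y'$, which is not an edge.

We show that the line may instead offer a choice between the two artificial edges $xx'$ and $yy'$, which we call *jumps*. Every solution using jumps can be converted into a real forest (Lemma 8). Hence $\mathcal N$ is induced by a graphic and a cographic matroid, and flows can optimize over it.

**Processing many lines at once.** Lines that are harmless separately may interfere with one another. We show that any two interfering lines yield an augmentation, and that all interference can be resolved in one pass (Lemma 16). Random sampling then ensures that a round finds many augmentations, finds many independent lines of rank one, or explores many lines of the optimum.

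## 4 Fast exact algorithm (Proof of Theorem 1)

Run the algorithm of Theorem 2 with $\varepsilon=\bar\nu^{-1/2}$. The result is at most $\sqrt\nu$ lines short. Apply Lemma 3 until the matching is maximum. Both stages take $\tilde O(\sqrt\nu\cdot\mathrm{MCF}(m))$ time. ∎

## 5 Blossoms and states: definitions and structural properties

### 5.1 Critical sets

**Definition 4.** Let $Z$ be a set of lines of rank $2k+1$ in a graph $\Gamma$. We call $Z$ *critical*, and write $k(Z)=k$, if every block $H$ of $Z$ satisfies the following.

- **(C1)** After identifying any two distinct vertices of $H$, the set $Z$ contains a matching with $k$ lines.
- **(C2)** After moving any nonempty proper subset of the ends of $H$ at one vertex to a new vertex, $Z$ contains a matching with $k+1$ lines.

These operations change the rank by $-1$ and $+1$, so both matchings are perfect. Criticality depends only on the blocks of $Z$.

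**Lemma 5.** *A single line of rank one is critical. If $Z$ is critical in $\Gamma$ and $k=k(Z)$, then the following hold.*

*(a) If identifying vertices leaves $Z$ with rank at least $2k$, then $Z$ still contains a matching with $k$ lines.*

*(b) If splitting a vertex raises the rank of $Z$, then $Z$ contains a matching with $k+1$ lines in the new graph.*

*(c) $Z$ remains critical after adding any lines of rank two that lie in $\langle Z\rangle$.*

*Proof.* The first assertion is immediate.

(a) If the rank is unchanged, use any matching from (C1). Otherwise a spanning forest $B$ of $Z$ acquires a unique cycle $C$. Let $H$ be a block that meets $C$. Then $C\cap H$ is a single path in the tree $B\cap H$, since joining two such paths through that tree would give a second cycle.

Apply (C1) to the endpoints $x,y$ of this path. The resulting matching does not connect $x$ and $y$ in $H$. The space $\langle Z\rangle$ is the direct sum of the spans of the blocks, so the matching does not span the sum of $C$. It therefore remains a forest.

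(b) Some block has ends on both sides of the split. The matching given by (C2) has a unique cycle in $\Gamma$, and the split opens that cycle.

(c) Condition (C1) for the larger set follows from (a). Consider a split as in (C2). If it raises the rank of $Z$, use (b). Otherwise $Z$ is still critical by (B), and some added line $\ell$ has left its span. Contracting $\ell$ lowers the rank of $Z$ by exactly one. By (a), $\ell$ extends to a matching with $k+1$ lines. ∎

### 5.2 Jumps

**Definition 6.** Let $Z$ be critical in $G/\mathcal Q$. Its *outer edges* are a spanning forest of $Z$ in $G/\mathcal Q$. For each block of $Z$ and each class, join the ends of that block lying in that class by a tree of artificial edges, called *jumps*. The *group* $S_Z$ consists of the outer edges and the jumps.

There are $O(|Z|)$ jumps. There is at least one, because $Z$ has an even number of edges and odd rank. The sum of a cycle of $Z$ in $G/\mathcal Q$ is a sum of jumps, which gives the following.

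**Observation 7.** *The space $\langle Z\rangle\cap\langle\mathcal Q\rangle$ is contained in the span of the jumps of $Z$. If a refinement of $\mathcal Q$ keeps every jump inside a class, then it does not change the rank or the blocks of $Z$.*

The algorithm stores a matching with $k(Z)$ lines for each critical set $Z$.

**Lemma 8.** *Let $X$ be a family of disjoint critical sets in $G/\mathcal Q$, and choose $o_Z\in S_Z$ for each $Z\in X$. Let $F_{\rm out}$ and $F_{\rm in}$ be sets of further edges, with each edge of $F_{\rm in}$ inside a class. Suppose that*

- *$F_{\rm out}$ and the unchosen outer edges form a forest in $G/\mathcal Q$, and*
- *$F_{\rm in}$ and the chosen jumps form a forest on $V$.*

*In near-linear time we can find $M_Z\subseteq Z$ such that $F=F_{\rm in}\cup F_{\rm out}\cup\bigcup_Z M_Z$ is a forest on $V$. Here $M_Z$ has $k(Z)$ lines if $o_Z$ is an outer edge, and $k(Z)+1$ lines if $o_Z$ is a jump. The cycle space of $F\setminus F_{\rm in}$ in $G/\mathcal Q$ is generated by one cycle from each $M_Z$ of the second kind.*

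*Proof.* Call the two given forests the outer and inner forest. We treat the sets $Z$ one at a time.

Suppose $o_Z$ is an outer edge. Remove the edges of $Z$ from the outer forest and contract the rest of that forest. The rank of $Z$ is still at least $2k(Z)$. Lemma 5(a) gives a matching $M_Z$, which we insert into the outer forest.

Suppose $o_Z$ is a jump, belonging to a block $H$ and a class $P$. Remove it from the inner forest. Separate the ends of $H$ in $P$ that lie in the tree of one endpoint of $o_Z$ from the other ends. Condition (C2) gives $M_Z$.

In $G/\mathcal Q$, this set spans $Z$ and has a unique cycle $C_Z$. The two ends of $C_Z$ in $P$ lie in different trees of the inner forest. Insert that pair into the inner forest, and call $P$ the *anchor* of $C_Z$.

In either case $M_Z$ is found from the stored matching by at most one call to Lemma 3 on $O(|Z|)$ edges. Link-cut trees supply the contracted graphs and the separations.

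The statement about cycle spaces is now clear. Suppose that $F$ contains a cycle $C$. Then $C\setminus F_{\rm in}$ is a nonempty union of cycles $C_Z$. The incidence graph between these cycles and the classes is a forest, since otherwise their union would contain a further cycle.

Start at a class on one of these cycles. While a cycle through the current class is anchored elsewhere, move to its anchor. This walk never backtracks, so it stops at a class $P$ at which all incident cycles are anchored.

Every vertex of $P$ has even degree in $C$. Hence the inserted pairs of those cycles, together with the edges of $C\cap F_{\rm in}$ in $P$, form a nonempty even subgraph of the inner forest. This is impossible. ∎

### 5.3 States

**Definition 9.** A *state* consists of

- a partition $\mathcal Q$ of $V$;
- a family $\mathcal B$ of disjoint critical sets of $G/\mathcal Q$, called *blossoms*;
- a forest $U\subseteq E$ disjoint from the blossoms.

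The *inner graph* $R$ on $V$ consists of $U$ and all jumps. We require its connected components to be the classes of $\mathcal Q$.

The edges outside the blossoms are *ports*. The *outer graph* on $\mathcal Q$ consists of all outer edges and all ports outside $U$. We put
$$\mathcal D=M(\text{outer graph})\oplus M^*(R).$$

In the analysis we also allow *test edges*, which are arbitrary extra edges treated as ports outside $U$.

For a set $D$ of elements of $\mathcal D$, let $b(D)$ be the rank of its outer part. Let $c(D)$ be the number of extra components of $R-D$. For $X\subseteq\mathcal B$, write $S_X=\bigcup_{Z\in X}S_Z$ and $k(X)=\sum_{Z\in X}k(Z)$. For a set $I$ of ports, define
$$h(X,I)=|X|+|I|-\eta(S_X\cup I)=b(S_X\cup I)-c(S_X\cup I)-2k(X)+|I\cap U|, \tag{1}$$
and let $\rho(I)=\min_X h(X,I)$. The *size* of the state is
$$s=2k(\mathcal B)+2\dim\langle\mathcal Q\rangle-|U|. \tag{2}$$

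A *solution for $I$* is an independent set of $\mathcal D$ consisting of $I$ and all but one element of every group. A forest $F$ is *admissible* if it consists of ports and whole lines of blossoms. For such a forest, $\Delta(F)$ is the set of ports in $F\triangle U$.

**Lemma 10.** *Every admissible forest satisfies $|F|\le s+\rho(\Delta(F))$. Moreover, the following are equivalent:*

1. *$\rho(I)=|I|$;*
2. *there is a solution for $I$;*
3. *there is an admissible forest with $\Delta(F)=I$ and $|F|=s+|I|$.*

*Proof.* Put $I=\Delta(F)$, fix $X\subseteq\mathcal B$, and let $D=S_X\cup I$. Let $\mathcal P$ be the partition into components of $R-D$.

By Observation 7, each blossom $Z\notin X$ has rank $2k(Z)+1$ modulo $\mathcal P$. Let $d_Z=\dim(\langle F\cap Z\rangle\cap\langle\mathcal P\rangle)$. Then $|F\cap Z|\le2k(Z)+1+d_Z$. Since the left side is even, $|F\cap Z|\le2k(Z)+2d_Z$.

Let $d=\sum_{Z\notin X}d_Z$, and let $F'$ be the part of $F$ outside these blossoms. Since $F$ is independent,
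$$d+|U\setminus I|\le\dim\langle\mathcal Q\rangle-c(D),\qquad d+|F'|\le\dim\langle\mathcal Q\rangle+b(D).$$
Adding these inequalities gives $|F|\le2k(\mathcal B\setminus X)+2d+|F'|\le s+h(X,I)$.

Since $\rho(I)\le|I|$, this also shows that 3 implies 1. By (R), 1 implies 2.

Finally, let $Y$ be a solution for $I$. Extend $U\setminus I$ to a spanning forest of $R-Y$. This uses $\dim\langle\mathcal Q\rangle-|U\setminus I|$ jumps, all from different blossoms. Choose these jumps as the elements $o_Z$. In each other blossom choose an outer edge, taking the one omitted by $Y$ if there is one. Lemma 8 with $F_{\rm in}=U\setminus I$ and $F_{\rm out}=I\setminus U$ gives the forest in 3. ∎

A state is *feasible* if $\rho(\emptyset)=0$. The function $h$ is submodular in the pair $(X,I)$, and adding a port increases it by $0$ or $1$. So in a feasible state, $\rho$ is the rank function of a matroid $\mathcal N$ on the ports.

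A state is *reduced* if $h(X,\emptyset)\ge1$ for every nonempty $X$. In that case it is feasible, and every group is independent in $\mathcal D$.

A line outside the blossoms is *broken* if exactly one of its edges is in $U$. Otherwise it is *open*. The *rank* of an open line means its rank in $\mathcal N$, unless we say otherwise.

### 5.4 Lines of rank one

Call $(X,I)$ *tight* if $h(X,I)=\rho(I)$. For fixed $I$, the tight sets $X$ are closed under union and intersection.

**Lemma 11.** *In a reduced state, let $(X_1,I_1)$ and $(X_2,I_2)$ be tight, with $I_1,I_2$ skew in $\mathcal N$. Then $X_1\cap X_2=\emptyset$, the pair $(X_1\cup X_2,I_1\cup I_2)$ is tight, and the sets $S_{X_j}\cup I_j$ are skew in $\mathcal D$.*

*Proof.* Submodularity gives
$$h(X_1\cup X_2,I_1\cup I_2)+h(X_1\cap X_2,\emptyset)\le\rho(I_1\cup I_2).$$
So the second term vanishes and equality holds. ∎

Let $\ell$ be an open line of rank one in a reduced state. Let $X_\ell$ be the smallest set with $h(X_\ell,\ell)=1$, and put
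$$D_\ell=S_{X_\ell}\cup\ell,\qquad Z_\ell=\ell\cup\bigcup X_\ell,\qquad b_\ell=b(D_\ell),\qquad c_\ell=c(D_\ell).$$
By (1),
$$b_\ell+c_\ell=2k_\ell+1,\qquad\text{where } k_\ell=k(X_\ell)+c_\ell-[\ell\subseteq U]. \tag{3}$$

We will turn $Z_\ell$ into a blossom, and we need to prove its criticality in several graphs.

Let $\Gamma$ be any graph containing the edges of $Z_\ell$. Draw the inner elements of $D_\ell$ between the same ends in $\Gamma$, and let $\mathcal Q_\Gamma$ be the partition into their components. Call $\Gamma$ a *model* if each blossom of $X_\ell$ has the same blocks in $\Gamma/\mathcal Q_\Gamma$ as in $G/\mathcal Q$.

A model defines a matroid $\mathcal D_\Gamma$ on $D_\ell$. It is the direct sum of the graphic matroid of the outer elements in $\Gamma/\mathcal Q_\Gamma$ and the cographic matroid of the inner elements. For example, contracting $R-D_\ell$ in $G$ gives a model with $\mathcal D_\Gamma=\mathcal D|D_\ell$.

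**Lemma 12.** *Let $\Gamma$ be a model.*

*(a) If $\mathcal D_\Gamma$ is an elementary lift or quotient of $\mathcal D|D_\ell$, then $Z_\ell$ has a perfect matching in $\Gamma$.*

*(b) If $\mathcal D_\Gamma=\mathcal D|D_\ell$, then $Z_\ell$ is critical in $\Gamma$ and has rank $2k_\ell+1$.*

*Proof.* Suppose a base of $\mathcal D_\Gamma$ omits exactly one element of every group. Its outer part and the complement of its inner part are spanning forests. Lemma 8 turns them into a forest in $Z_\ell$ whose size is the outer rank plus the inner rank. No subset of $Z_\ell$ has larger rank. So this forest spans $Z_\ell$ and all elements of $D_\ell$. It is a matching if the base contains both edges of $\ell$ or neither.

(a) In $\mathcal D$ we have $\eta(D_\ell)=|X_\ell|+1$. By minimality, $\eta(S_X\cup\ell)\le|X|$ for every proper subset $X$ of $X_\ell$. Hence, in an elementary lift, (R) gives a suitable base containing both edges of $\ell$.

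By reducedness, $\eta(S_X)\le|X|-1$ for nonempty $X$. Hence, in an elementary quotient, (R) gives a suitable base containing neither edge.

(b) One edge of $\ell$ is not a loop of $\mathcal N$. By (R), there is a suitable base containing just that edge of $\ell$. So $Z_\ell$ has rank $b_\ell+c_\ell$.

For (C1), identify two vertices $x,y$ of a block.

- If they are in the same class of $\mathcal Q_\Gamma$, we get a model whose cographic part is an elementary lift. Apply (a).
- Otherwise $xy$ is a non-loop spanned by the outer elements, and contracting it gives an elementary quotient. Take a base as in (a), and apply Lemma 8 with $xy$ added to $F_{\rm out}$. The rest of the resulting forest is the required matching.

For (C2), split a vertex into $w',w''$. The rank of $Z_\ell$ increases.

- If the inner elements still connect $w'$ and $w''$, the outer graph is unchanged. The cographic part becomes an elementary quotient.
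- Otherwise the cographic part is unchanged and one class splits. By Observation 7 we again have a model. Its outer rank must increase, so it is an elementary lift.

In both cases (a) applies. ∎

The next lemma is our only use of flows. It is proved in Section 8.

**Lemma 13.** *Given a feasible state and a sequence of ports, we can compute the following w.h.p. in $\tilde O(\mathrm{MCF}(m))$ time:*

- *the greedy base $I$ of the sequence in $\mathcal N$, and a solution for $I$;*
- *the largest $X$ with $(X,I)$ tight, and all ports spanned by $I$;*
- *if the state is reduced, all open lines $\ell$ of rank one that meet $I$, with their sets $X_\ell$.*

## 6 Three operations on states

Each operation takes $\tilde O(\mathrm{MCF}(m))$ time and returns a reduced state. Primes refer to the new state.

### 6.1 Fixing independent ports

**Lemma 14 (Fix).** *Let $I$ be independent in a feasible state. Let $X_0$ be the largest set with $(X_0,I)$ tight, and put $D_0=S_{X_0}\cup I$. We can compute a reduced state with blossoms $\mathcal B\setminus X_0$ such that:*

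*(i) $s'=s+|I|$, and $U'$ consists of $U\triangle I$ and some whole lines from $X_0$.*

*(ii) $R'$ is $R-D_0$ plus bridges. Apart from loops, $\mathcal D'=\mathcal D/D_0$ and $\mathcal N'=\mathcal N/I$. The edges of $I$ and of the removed blossoms lie inside classes and are loops of $\mathcal D'$.*

*(iii) If $I\cap U=\emptyset$ and $D$ is skew to $D_0$ in $M^*(R)$, then the components of $R'-D$ are unions of components of $R-D$.*

*Proof.* Let $Y$ be a solution for $I$. By tightness, $Y\cap D_0$ is a base of $D_0$. Put $b=b(D_0)$ and $c=c(D_0)$. Let $F_{\rm in}\supseteq U\setminus I$ be a spanning forest of $R-D_0$. The jumps of $X_0$ omitted by $Y$ extend it to a spanning forest of $R$.

Apply Lemma 8 to $X_0$, choosing the omitted elements and taking $F_{\rm out}=I\setminus U$. Let $M_0$ be the union of the resulting lines. Set $U'=(U\triangle I)\cup M_0$, and obtain $\mathcal Q'$ by merging classes along the outer elements of $D_0$.

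The forest $F_{\rm in}\cup F_{\rm out}\cup M_0$ lies inside classes of $\mathcal Q'$. It has
$$(\dim\langle\mathcal Q\rangle-c)+(b+c)=\dim\langle\mathcal Q'\rangle$$
edges, so it spans those classes. This proves the claims about $R'$ and $\mathcal D'$. Equations (1) and (2) give $s'=s+h(X_0,I)=s+|I|$.

For the surviving blossoms and ports,
$$h'(X,T)=h(X\cup X_0,T\cup I)-|I|.$$
By maximality of $X_0$, we have $h'(X,\emptyset)\ge1$ for nonempty $X$. In particular, the outer edges of each surviving blossom remain a forest, so it remains critical by (B).

Submodularity gives $h(X\cup X_0,T\cup I)\le h(X,T\cup I)$. Therefore $\rho'(T)=\rho(T\cup I)-|I|$.

For (iii), the $c$ cycles from Lemma 8 give $c$ vectors in $\langle M_0\rangle$ that are spanned by the jumps of $X_0$. They are independent modulo $R-D_0$. By skewness, those jumps have rank $c$ modulo $R-D_0-D$. So $R'-D$ spans all of them. ∎

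### 6.2 Absorbing covered lines

An open line outside $U$ is *covered* if, in $G/\mathcal Q$, it has rank at most one or lies in the span of one blossom. A covered line has rank at most one in $\mathcal N$. It remains covered when other ports are fixed.

**Lemma 15 (Absorb).** *In a reduced state, we can identify all covered lines and put those of positive rank into blossoms. The size is unchanged, and the rank of a set of test edges does not decrease.*

*Proof.* Only the span test needs an algorithm. We use an idea from [Ter26]. Extend the outer part of a solution for $\emptyset$ to a spanning forest of the outer graph.

Suppose $\{p,q\}$ has rank two in $G/\mathcal Q$ and lies in the span of a blossom $Z$. The solution omits at most one outer edge of $Z$. So one of $p,q,p+q$ is a sum of forest edges from $Z$ alone. Lowest common ancestor queries find one forest edge in each of these three sums. This leaves three candidate blossoms, which we test using stored component labels.

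Make each line of rank one in $G/\mathcal Q$ a new blossom. Add each covered line of rank two in $G/\mathcal Q$ to its blossom. Lemma 5 shows that this is a state, and its size is unchanged.

An admissible forest for which $\Delta(F)$ consists of test edges remains admissible. By Lemma 10, the new state is feasible, and independent sets of test edges remain independent. Finish with $\mathrm{Fix}(\emptyset)$. ∎

### 6.3 Merging independent lines of rank one

**Lemma 16 (Merge).** *In a reduced state, let $\ell_1,\dots,\ell_t$ be open lines of rank one with joint rank $t$. We can select $2g$ of them, for some $g\ge0$, and compute a reduced state such that:*

*(i) $s'=s+2g$, and no line becomes broken.*

*(ii) $\rho'(T)\ge\rho(T)-2g$ for every set $T$ of test edges.*

*(iii) For every unselected line, $Z_{\ell_i}$ is a blossom. Test copies of one edge from each of these $t-2g$ lines are independent in $\mathcal N'$.*

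*(iv) The edges of every line that leaves the blossoms lie inside classes.*

*Proof.* Write $X_i,D_i,Z_i,b_i,c_i,k_i$ for the data of $\ell_i$. By Lemma 11, the $X_i$ are disjoint and the $D_i$ are mutually skew. Let $\mathcal P$ be the partition into components of $R-\bigcup_iD_i$.

In Steps 1 and 2 we work in $G/\mathcal P$. Let $A_i$ be the span of the inner elements of $D_i$, and let $W$ be the span of all elements of $\bigcup_iD_i$. By skewness, $\dim A_i=c_i$ and $\dim W=\sum_i(b_i+c_i)$.

**Step 1: one forest for each line.** Choose a non-loop $p_i\in\ell_i$ for each $i$, and take a solution for $\{p_1,\dots,p_t\}$. It contains a base of every $D_i$.

Apply Lemma 8 to $\bigcup_iX_i$. Here $F_{\rm out}$ consists of the $p_i$ outside $U$. The set $F_{\rm in}$ consists of a spanning forest of $R-\bigcup_iD_i$ and the mates of the $p_i$ in $U$. We obtain a spanning forest $\Phi=\bigcup_iF_i$ of $W$, where $F_i\subseteq Z_i$ consists of $k_i$ lines and one edge of $\ell_i$.

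Modulo $\mathcal Q$, the set $F_i$ has $c_i$ independent cycles. Each lies in a blossom of $X_i$ or is an edge of $\ell_i\cap U$. By Observation 7, their sums lie in $A_i$. Hence $A_i\subseteq\langle F_i\rangle$.

*Claim.* Let $F\subseteq\bigcup_{j\ne i}Z_j$ be a forest such that $F\cup F_i$ spans $W$ and has nullity $e\in\{0,1\}$. Contract $F$. If $e=0$, then $Z_i$ is critical. If $e=1$, then $Z_i$ has a perfect matching.

To prove the claim, let $W_i$ be the span of all the $A_j$ and the outer elements of the $D_j$ with $j\ne i$. It contains $F$ and has dimension $\dim W-b_i$. We also have
$$|F|=\dim W-b_i-c_i+e,\qquad\dim(\langle F\rangle\cap A_i)\le e.$$
Consequently $\langle F\rangle+A_i=W_i$ and $\dim(\langle F\rangle\cap A_i)=e$.

By skewness, contracting $W_i$ does not change the outer matroid on $D_i$. In particular, the blossoms of $X_i$ keep their blocks. So contracting $F$ gives a model. Its matroid is $\mathcal D|D_i$ if $e=0$, and an elementary lift of it if $e=1$. Lemma 12 proves the claim.

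**Step 2: pairing interfering lines.** Initially every index is active. Process the indices in order, skipping inactive ones. For index $i$, look for an edge of $Z_i$ whose path in $\Phi$ contains an edge $u\in F_j$, where $j\ne i$ is active.

Suppose there is one. By the claim, $Z_i$ is critical modulo $\Phi\setminus F_i$. Uncontracting $u$ raises its rank. Lemma 5(b) gives a matching $M'\subseteq Z_i$ with $k_i+1$ lines such that $(\Phi\setminus F_i)-u+M'$ is a spanning forest.

Now apply the claim to $j$ with $F=(\Phi\setminus(F_i\cup F_j))\cup M'$ and $e=1$. It supplies $k_j$ further lines. Thus $Z_i\cup Z_j$ has a perfect matching modulo $\Phi\setminus(F_i\cup F_j)$.

One call to Lemma 3 finds such a matching from the $k_i+k_j$ lines in $F_i\cup F_j$. Replace $F_i\cup F_j$ by it, and make $i$ and $j$ inactive. Each $Z_i$ is scanned once and takes part in at most one replacement. Link-cut trees that store the smallest and largest active index on a path therefore give total time $\tilde O(m)$.

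Let $g$ be the number of pairs, and let $\Phi^\circ$ be the union of their perfect matchings. Edges of $\Phi^\circ$ are never removed. So for every index $i$ that remains active,
$$Z_i\subseteq\langle F_i\cup\Phi^\circ\rangle\quad\text{in }G/\mathcal P. \tag{4}$$

**Step 3: making the gains.** Let $X^\circ,D^\circ,L^\circ$ be the unions of $X_i,D_i,\ell_i$ over the paired indices. Form an intermediate state by removing the blossoms $X^\circ$, deleting $L^\circ$ from $U$, and taking the components of $R-D^\circ$ as classes. This is a state by Observation 7. By (2) and (3), its size is smaller by $\sum2k_i$, summed over the paired indices.

The set $\Phi^\circ$ is a forest in the new outer graph, because $A_i\subseteq\langle F_i\rangle$ for active $i$. It has $b(D^\circ)+c(D^\circ)$ edges. So contracting it gives the old outer graph with the outer part of $D^\circ$ contracted. Writing $h_1$ for the intermediate function, we get
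$$h_1(X,T\cup\Phi^\circ)-|\Phi^\circ|=h(X\cup X^\circ,T\cup L^\circ)-2g. \tag{5}$$

Since $\rho(L^\circ)=2g$, the set $\Phi^\circ$ is independent in the intermediate state, which is thus feasible by Lemma 10. Apply $\mathrm{Fix}(\Phi^\circ)$. The size becomes $s+2g$, and no line is broken. By (5), the new rank of a set $T$ of surviving ports is at least $\rho(T\cup L^\circ)-2g$.

**Step 4: forming the blossoms.** Let $X_0$ be the set removed by this Fix, and let $R_2$ be the resulting inner graph. By (5), the pair $(X_0\cup X^\circ,L^\circ)$ was tight in the original state. Lemma 11 shows that the active $D_i$ are disjoint from and skew to $S_{X_0}\cup D^\circ$. Their matroids and minimal sets $X_i$ are therefore unchanged, and the active lines still have joint rank $t-2g$.

Let $\mathcal P'$ be the partition into components of $R_2-\bigcup_{i\text{ active}}D_i$. By Lemma 14(iii), it is coarser than $\mathcal P$, and the edges of $\Phi^\circ$ lie inside its classes. So (4) shows that each active $Z_i$ has rank at most $2k_i+1$ modulo $\mathcal P'$.

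Modulo the still coarser partition given by $R_2-D_i$, the set $Z_i$ is critical of rank $2k_i+1$, by Lemma 12(b). By (B), it is critical in $G/\mathcal P'$.

Take $\mathcal P'$ as the new partition. For each active $i$, replace $X_i$ by the blossom $Z_i$, store the lines of $F_i$ with it, and delete $\ell_i$ from $U$. This is a state by Observation 7. Its size is unchanged by (2) and (3).

Admissible forests for which $\Delta(F)$ consists of test edges remain admissible. Lemma 10 gives feasibility and (ii).

Before this last change, there is an admissible forest of size $s'+t-2g$ with $\Delta(F)=\{p_i:i\text{ active}\}$. It contains exactly one edge of each active $\ell_i$. Replacing these edges by test copies proves the independence in (iii).

Finish with $\mathrm{Fix}(\emptyset)$. It cannot remove a blossom $Z_i$, because the corresponding test edge is not a loop. Statement (iv) follows from Step 3 and Lemma 14(ii). ∎

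Call a line in a blossom *merged* if it last entered the blossoms as one of the lines $\ell_i$ above.

**Lemma 17.** *Start with no blossoms, and apply Merge only to uncovered lines. Then there are always at most $3s/2$ merged lines.*

*Proof.* Put $\phi(0)=0$ and $\phi(k)=3k-1$ for $k\ge1$. We assign to each blossom a subspace $\Lambda_Z\subseteq\langle Z\rangle\cap\langle\mathcal Q\rangle$ with two properties:

- the sum of $\langle U\rangle$ and all the $\Lambda_Z$ is direct;
- $Z$ has at most $\dim\Lambda_Z+\phi(k(Z))$ merged lines.

This bounds the total by $\dim\langle\mathcal Q\rangle-|U|+3k(\mathcal B)\le3s/2$.

Absorb preserves the assignment, with $\Lambda_Z=0$ for new blossoms. Each $\Lambda_Z$ is spanned by jumps. It therefore survives the splitting of classes and the addition of bridges in Fix and in Step 3.

In Step 4, define
$$\Lambda_{Z_i}=\Big(\langle\ell_i\cap U\rangle\oplus\bigoplus_{Z\in X_i}\Lambda_Z\Big)\cap\langle\mathcal P'\rangle.$$
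The intersection loses at most $c_i$ dimensions. The $\phi$ terms increase by at least $2(k_i-k(X_i))$. We must show that the bound increases by at least one.

If $\ell_i\subseteq U$, the increase is at least $(2-c_i)+2(c_i-1)=c_i$. Here $c_i\ge1$, because $b_i=2k(X_i)+c_i-1$ and feasibility gives $b_i\ge2k(X_i)$.

If $\ell_i$ is outside $U$, the increase is at least $-c_i+2c_i=c_i$. Suppose $c_i=0$, so that $b_i=2k(X_i)+1$. Since $\ell_i$ is uncovered, at least two blossoms in $X_i$ have $k(Z)>0$. The $\phi$ terms then increase by at least one. ∎

## 7 Fast $(1-\varepsilon)$-approximation algorithm (Proof of Theorem 2)

A *phase* receives a matching $M$ and an integer $K$ with $C\sqrt{\bar\nu}\log^2n\le K\le\bar\nu$, where $C$ is a large constant. Set
$$\lambda=\lceil\log_{4/3}m\rceil+1,\qquad \kappa=\Big\lfloor\frac K{\lambda+1}\Big\rfloor,\qquad \gamma=\Big\lceil\frac{41\lambda\bar\nu}{\kappa}\Big\rceil,\qquad f=\Big\lfloor\frac{\kappa}{32\gamma}\Big\rfloor.$$
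Both $f$ and $\kappa$ are at least a large multiple of $\log n$.

Let $x=s-|M|$. The number of broken lines is at most $x$. To *reset* the list $\mathcal L$ means to fill it with all open uncovered lines. All samples are independent and uniform. The greedy base of a sample is computed from its edges, line by line.

> **Algorithm 1: one phase**
>
> 1. Start with $U=M$, no blossoms, and the components of $M$ as classes. Reset $\mathcal L$.
> 2. While $x<\kappa/8$, for at most $40\gamma$ iterations, do the following.
>    - **(a)** If $\mathcal L=\emptyset$, apply Absorb, reset $\mathcal L$, and end the iteration.
>    - **(b)** Sample $f$ lines from $\mathcal L$, compute their greedy base $I$, and apply $\mathrm{Fix}(I)$. Delete broken and covered lines from $\mathcal L$. If at least $f/8$ lines had both edges in $I$, call this a *gain iteration*. End the iteration if it is a gain iteration or if $\mathcal L=\emptyset$.
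>    - **(c)** Sample $\kappa$ lines from $\mathcal L$ and compute their greedy base $I$. If at least $\kappa/4$ lines of rank one meet $I$, apply Merge to them and reset $\mathcal L$. Otherwise delete from $\mathcal L$ all lines spanned by $I$.
> 3. Use Lemmas 10 and 13 to find an admissible forest $F$ of size $s$ with $\Delta(F)=\emptyset$. Return its whole lines.

A *round* is the period between consecutive resets.

**Lemma 18.** *W.h.p., every iteration that reaches (b) is a gain iteration, calls Merge, or shrinks $\mathcal L$ to at most three quarters of its size.*

*Proof.* Let $\mathcal L_0$ be the list at the start of the iteration. Reveal the samples in (b) one at a time. A sample contributes both edges exactly when it has rank two modulo the earlier samples. The number of lines with this property never increases.

If more than $|\mathcal L_0|/4$ such lines remain at the end, then every sample had probability more than $1/4$ of contributing both edges. A Chernoff bound shows that, except with probability $e^{-f/32}$, either this is a gain iteration or at most $|\mathcal L_0|/4$ lines of rank two remain after Fix.

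Assume the latter, and reveal the samples in (c). While more than $3|\mathcal L_0|/4$ lines of the list are unspanned, more than $|\mathcal L_0|/2$ are both unspanned and of rank one. Each sample then contributes a line of rank one with probability more than $1/2$. Except with probability $e^{-\kappa/16}$, we obtain $\kappa/4$ such lines or the list shrinks as claimed. ∎

Thus each round has at most $\lambda$ non-gain iterations that reach (b).

**Lemma 19.** *If $\nu\ge|M|/2+K$, then w.h.p. Algorithm 1 returns at least $|M|/2+\kappa/256$ lines.*

*Proof.* Fix a maximum matching $M^*$. Consider the algorithm while $x<\kappa/8$. We associate with each completed round a set of test edges, called its *tokens*. Each token is a copy of an edge of a different line that enters the blossoms in that round.

If the round ends with Merge, use the test edges from Lemma 16(iii). They are independent, and there are at least $\kappa/4-2g$ of them.

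Suppose the round ends with Absorb. Just before that call, Lemma 10 gives
$$\rho(\Delta(M^*))\ge2\nu-s\ge2K-x.$$
Broken lines contribute at most $2x$ to this rank.

Every uncovered open line was either deleted in (c) during this round, or became open through Fix and has rank zero. The lines deleted in one execution of (c) have total rank at most $2\kappa$, and ranks only decrease within a round. So uncovered open lines contribute at most $2\kappa\lambda$.

The remaining ports of $\Delta(M^*)$ belong to covered lines of $M^*$. Their rank is at least
$$2K-3x-2\kappa\lambda\ge\kappa.$$
Choose $\kappa$ independent ones. They lie on different lines, because covered lines have rank at most one. Their test copies are the tokens of the round.

A token is *alive* until its line leaves the blossoms. At that point it is a loop, and we discard it without changing any rank. By Lemmas 14–16, the rank of the tokens of a round subsequently drops by at most the increase in $x$. Hence every completed round has at least $\kappa/4-x\ge\kappa/8$ alive tokens.

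Alive tokens belong to distinct lines, each of which is merged or belongs to $M^*$. By Lemma 17, their number is at most $\nu+3s/2\le5\bar\nu$. So at most $40\bar\nu/\kappa$ rounds are completed, and at most $41\bar\nu/\kappa$ are started.

It follows that at most $\gamma$ non-gain iterations reach (b), and at most $\gamma$ iterations call Absorb. Each gain iteration increases $x$ by at least $f/4$, so there are at most $32\gamma+1$ of those. The loop therefore ends with $x\ge\kappa/8$.

It remains to count the gains. The output has $(s-\beta)/2$ lines, where $\beta$ is the number of broken lines. So it gains one line for each line with both edges fixed in (b), and one for each pair in Merge.

Calls to Fix in non-gain iterations contribute at most $2f\gamma\le\kappa/16$ to $x$. A gain iteration gains at least one line per $16$ units of $x$. Merge gains one line per $2$ units. The total gain is at least $\kappa/256$. ∎

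*Proof of Theorem 2.* Let
$$K_0=\Big\lceil\max\{\varepsilon\bar\nu/2,\ C\sqrt{\bar\nu}\log^2n\}\Big\rceil.$$
Start with the empty matching. Consider the values $K=2^jK_0\le\bar\nu$, $j\ge0$, in decreasing order. For each $K$, repeat Algorithm 1 until a phase gains fewer than $\kappa/256$ lines.

By Lemma 19, the matching is then fewer than $K$ lines short. It was fewer than $2K$ lines short when this value of $K$ began, so only $O(\log n)$ phases are needed. Each phase has $\tilde O(\bar\nu/K)$ iterations. The total time is
$$\tilde O\big((\bar\nu/K_0)\,\mathrm{MCF}(m)\big)=\tilde O(\mathrm{MCF}(m)/\varepsilon).$$

If the first term defines $K_0$, the matching is at most $\varepsilon\nu$ lines short. Otherwise $\sqrt{\bar\nu}=\tilde O(1/\varepsilon)$, so $K_0=\tilde O(1/\varepsilon)$. In that case we finish with at most $K_0$ calls to Lemma 3. ∎

## 8 Finding solutions via minimum-cost flow (Proof of Lemma 13)

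The mixing argument in this section follows [FSWZ26, Section 4]. We include a proof because we need it for a different combination of matroids.

**Lemma 20.** *Let $\tau$ be a spanning tree of a connected graph with $O(m)$ edges. In $\tilde O(m)$ time we can build an acyclic network and an integer $\theta=O(\log m)$ as follows. The sources are the non-tree edges and the sinks are the tree edges.*

*(a) There is a path from $q$ to $u$ exactly when $u$ lies on the tree path of $q$, and this path is unique.*

*(b) For every spanning tree $\tau'$, vertex-disjoint paths link $\tau'\setminus\tau$ onto $\tau\setminus\tau'$.*

*(c) If an edge set $\tau'$ has such a linkage, then the multigraph $(\theta-1)\tau+\tau'$ is a union of $\theta$ spanning trees.*

*Proof.* Take a centroid decomposition of $\tau$. Let $\theta$ be at least twice its number of levels.

For each piece and each edge $u$ in that piece, create a node. Give it an arc to the sink $u$, and an arc to the node of the next edge toward the centroid, if there is one.

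For a non-tree edge $q=xy$, take the smallest piece containing $x$ and $y$. Its centroid lies on the tree path of $q$. Connect $q$ to the nodes of the first edges on the paths from $x$ and from $y$ to this centroid, omitting empty paths. This proves (a).

By (a), the fundamental circuit matrix over $\mathbb F_2$ is the path matrix of the network. Its submatrix for $\tau'\setminus\tau$ and $\tau\setminus\tau'$ is nonsingular. A separator with $t$ nodes would bound the rank of this submatrix by $t$. Menger's theorem gives (b).

For (c), let $S$ be a nonempty vertex set, and let $\tau[S]$ have $j$ components. Consider a linkage path starting at an edge inside $S$. Either it ends in $\tau[S]\setminus\tau'$, or it reaches a first node whose edge is outside $\tau[S]$.

That edge touches a component of $\tau[S]$ and lies on a tree path between two components. There are at most $2(j-1)$ such edges, and each has at most $\theta/2$ nodes. Hence
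$$|\tau'[S]|-|\tau[S]|\le\theta(j-1).$$
So $(\theta-1)\tau+\tau'$ has at most $\theta(|S|-1)$ edges inside $S$. Since $|\tau'|=|\tau|$, the Nash-Williams theorem (see [Sch03]) gives (c). ∎

The decomposition in (c) can be computed in $\tilde O(\mathrm{MCF}(m))$ time. First use a maximum flow to orient the multigraph so that every vertex except a root has in-degree $\theta$. The result is $\theta$-edge-connected from the root. Gabow's algorithm [Gab95] then partitions it into $\theta$ undirected spanning trees in $\tilde O(m)$ time.

### 8.1 The greedy base

Delete the unlisted ports from $\mathcal D$. Give the listed ports distinct positive weights that decrease along the sequence. Give each group element a weight larger than their total.

Add to $\mathcal D$ a parallel copy of every element, with weight zero and belonging to no group. In the cographic part this means subdividing an edge. We may assume that both underlying graphs are connected.

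Consider the common independent sets of this matroid and of the partition matroid that allows at most $|S_Z|-1$ elements of each group. Scale the weights and add small positive random perturbations. The resulting weights $w$ are polynomially bounded integers. By the isolation lemma [MVV87], w.h.p. there is a unique optimum $Y^*$.

The set $Y^*$ is a base and omits exactly one element of each group. After removing the copies, it is a solution for the greedy base.

A base $Y$ corresponds to two spanning trees, using the complement in the cographic part. Call a set $F$ a *relaxed base at $Y$* if both corresponding edge sets have linkages as in Lemma 20.

One minimum-cost flow finds a heaviest relaxed base with the required count in every group. The network is built as follows.

- Give all nodes of the two networks from Lemma 20 unit capacity, and reverse the cographic network. Paths now run from added elements to removed elements.
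- Create a hub for each group, with supply equal to its required count minus its count in $Y$. One further hub serves all remaining elements and balances the supplies.
- Connect each hub to its elements outside $Y$ with cost $-w$. Connect its elements in $Y$ to the hub with cost $+w$.

By Lemma 20(b), the optimum $F$ satisfies $w(F)\ge w(Y^*)$. By Lemma 20(c), with a common value of $\theta$, the multiset $(\theta-1)Y+F$ decomposes into $\theta$ bases. Replace $Y$ by a uniformly random one of them.

Start with any base $Y_0$ and repeat this step $j$ times. Identifying sets with their indicator vectors, we obtain
$$\mathbb E[Y_j]=\delta Y_0+(1-\delta)z,\qquad\delta=(1-1/\theta)^j.$$
Here $z$ has the required group counts and satisfies $w(z)\ge w(Y^*)$.

Let $m'$ be the number of elements. The vector $\mathbb E[Y_j]/(1+\delta m')$ lies in both matroid polytopes. By Edmonds' matroid intersection polytope theorem (see [Sch03]), it is a convex combination of common independent sets.

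Its weight is at least $(1-O(\delta m'))w(Y^*)$, whereas every set other than $Y^*$ has weight at most $w(Y^*)-1$. So the coefficient of $Y^*$ is $1-O(\delta m'w(Y^*))$. For $j=O(\log^2n)$, a union bound over the elements gives $Y_j=Y^*$ w.h.p.

### 8.2 The tight sets

Return to the original $\mathcal D$. Extend the solution $Y$ for $I$ to a base $Y^+$, and call the elements of $Y^+\setminus Y$ *spare*.

Form a digraph on the elements. Each element outside $Y^+$ points to the other elements of its fundamental circuit. Each element of $Y\cap S_Z$ points to the omitted element of $S_Z$. By Lemma 20(a), reachability in this digraph has a representation with $\tilde O(m)$ arcs.

For $I'\subseteq I$, the equality $h(X,I')=|I'|$ holds exactly when $Y\cap(S_X\cup I')$ spans $S_X$. Equivalently, $S_X\cup I'$ contains no spare element and no arc leaves it. This gives three tests.

- The largest tight set for $I$ consists of the blossoms whose omitted elements reach no spare element.
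- A port is spanned by $I$ exactly when it reaches no spare element.
- A line $\{p,q\}$ with $p\in I$ and $q\notin I$ has rank one exactly when $q$ reaches neither a spare element nor an element of $I-p$. In that case $X_\ell$ consists of the blossoms reached from $q$.

Backward propagation records, for every node, whether it reaches a spare element and up to two elements of $I$ that it reaches. This decides all three tests in $\tilde O(m)$ time.

By Lemma 11, the sets $D_\ell$ in the last test are disjoint. After discarding auxiliary nodes that reach no element, the searches that list these sets are disjoint too. They take $\tilde O(m)$ time in total. ∎
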